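# Failure of unique continuation and approximate controllability on spaces with positive Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study unique continuation from open sets on metric measure spaces with Ricci curvature bounded from below.

The main result is that this property fails. For every $N>4$ and $\eta>0$, we construct an $\mathrm{RCD}(3-\eta,N)$ structure on the sphere $S^4$, uniformly close to the round one, with a Laplace eigenfunction supported in the $\eta$-neighborhood of a two-dimensional torus. This space is a limit of smooth six-manifolds with positive Ricci curvature.

It follows that a nonzero harmonic function on an $\mathrm{RCD}(0,N+1)$ space can vanish on a nonempty open set, which answers the weak unique continuation problem for RCD spaces in the negative. It also follows that the wave and heat equations need not be approximately controllable, and that smooth manifolds satisfy no uniform tunneling or three-ball estimate under a lower Ricci bound.

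The hypersurfaces in the proof resemble those used by Laurent and Léautaud [LL] for hypoelliptic equations.

## 1 Introduction and main results

### 1.1 Introduction

Let $(M,g)$ be a Riemannian manifold of dimension $n$, with a measure $\mathfrak m=e^{-V}\mathrm{vol}_g$. We denote by $\mathcal L=-\Delta_g+\langle\nabla V,\nabla\cdot\rangle$ the operator of the form $\int|dv|_g^2\,d\mathfrak m$. For $N>n$, the Bakry–Émery tensor is
$$\mathrm{Ric}_N=\mathrm{Ric}_g+\nabla^2V-\frac{dV\otimes dV}{N-n}.$$
The condition $\mathrm{RCD}(K,N)$ extends the inequality $\mathrm{Ric}_N\ge Kg$ to metric measure spaces, see [EKS]. Such spaces have a selfadjoint Laplacian, still denoted by $\mathcal L$. They include all measured Gromov–Hausdorff limits of $N$-manifolds with $\mathrm{Ric}\ge K$, which are called *Ricci limit spaces*.

**Definition 1.1.** A space has the *weak unique continuation property* if every harmonic function on a connected open set which vanishes on a nonempty open subset is identically zero.

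Smooth manifolds have this property, and on closed ones it is quantified by the tunneling estimate of Donnelly and Fefferman [DF]: normalized eigenfunctions satisfy $\|\varphi\|_{L^2(\omega)}\ge ce^{-C\sqrt\lambda}$ on each nonempty open set $\omega$.

In degenerate geometries the exponent changes. For analytic sub-Laplacians of step $k$, Laurent and Léautaud [LL] obtain $ce^{-C\lambda^{k/2}}$, and Grushin operators show that this is optimal. Spaces of Grushin type also occur as Ricci limit spaces [PW, DHPW].

Whether all RCD spaces, or all Ricci limit spaces, have at least the qualitative property of Definition 1.1 is a long-standing question, see [DZ]. We show that they do not.

### 1.2 Main results

#### 1.2.1 An eigenfunction vanishing on an open set

We write $S^4=\{(z_1,z_2,z_3)\in\mathbb C^2\times\mathbb R:\ |z_1|^2+|z_2|^2+z_3^2=1\}$, with round metric $g_0$, and set
$$\mathcal C=\{|z_1|=|z_2|=1/\sqrt2\},\qquad \omega_\eta=\{\mathrm{dist}_{g_0}(\cdot,\mathcal C)>\eta\}.$$

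**Theorem 1.2.** *Let $N>4$ and $0<\eta<1/10$. There are a continuous Riemannian metric $\bar g$ on $S^4$ and a measure $\mathfrak m=e^{-V}\mathrm{vol}_{\bar g}$, with $V$ continuous, such that $X=(S^4,\mathrm{dist}_{\bar g},\mathfrak m)$ has the following properties.*

1. *One has $|\bar g-g_0|_{g_0}+|V|\le\eta$, and $\bar g,V$ are smooth outside a closed hypersurface.*
2. *$X$ is an $\mathrm{RCD}(3-\eta,N)$ space. With normalized measures, it is a measured Gromov–Hausdorff limit of smooth metrics on $S^4\times S^2$ with $\mathrm{Ric}\ge3-\eta$.*
3. *There are $\lambda>0$ and a real function $u\in C^\infty(S^4)$ such that*
$$\mathcal Lu=\lambda u,\qquad u\not\equiv0,\qquad u=0\ \text{ on }\omega_\eta .$$

Note that all tangent cones of $X$ are Euclidean.

#### 1.2.2 Harmonic functions, waves and heat

**Corollary 1.3.** *The product $X\times\mathbb R$ is an $\mathrm{RCD}(0,N+1)$ space and a Ricci limit space. It does not have the weak unique continuation property.*

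**Corollary 1.4.** *On $X$, neither the heat equation $(\partial_t+\mathcal L)v=\mathbf 1_{\omega_\eta}h$ nor the wave equation $(\partial_t^2+\mathcal L)v=\mathbf 1_{\omega_\eta}h$ is approximately controllable, in any time.*

#### 1.2.3 Consequences for smooth manifolds

**Corollary 1.5.** *For each $\eta\in(0,1/10)$, there are smooth Riemannian manifolds $M_m=(S^4\times S^2,G_m)$ with $\mathrm{Ric}\ge2$, and Laplace eigenfunctions $\varphi_m$ with bounded eigenvalues, such that $\omega_\eta\times S^2$ contains a ball of radius $1$ and*
$$\|\varphi_m\|_{L^2(\omega_\eta\times S^2)}\big/\|\varphi_m\|_{L^2(M_m)}\longrightarrow0 .$$
*Moreover, on the manifolds $M_m\times\mathbb R$, which have $\mathrm{Ric}\ge0$, there are harmonic functions whose mean squares $I_m(R)$ over concentric balls of radius $R$ satisfy*
$$I_m(1)\to0,\qquad I_m(5)\ge c>0,\qquad I_m(10)\le C .$$

For comparison, a direct use of the scheme of [LL] gives a positive result under stronger assumptions. Its proof only combines known tools.

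**Proposition 1.6.** *Given $n\ge2$ and $v_0,D,r_0>0$, there are $C,k>0$ with the following property. On every closed connected $n$-manifold with $|\mathrm{Ric}|\le n-1$, volume at least $v_0$ and diameter at most $D$, every eigenfunction with eigenvalue $\lambda$ satisfies*
$$\|\varphi\|_{L^2(M)}\le Ce^{C\lambda^{k/2}}\|\varphi\|_{L^2(B(p,r_0))}\quad\text{for all }p\in M .$$

### 1.3 Comparison to other works

#### 1.3.1 Previous works on unique continuation under curvature bounds

The closest result is due to Deng and Zhao [DZ]. They prove the weak unique continuation property on $\mathrm{RCD}(K,2)$ spaces. For $N\ge4$, they construct $\mathrm{RCD}(K,N)$ spaces with a nonzero harmonic function vanishing to infinite order at one point. That example concerns *strong* unique continuation and leaves the weak property open.

Honda and Lu [HL] study Gel'fand's inverse problem on RCD spaces under additional regularity assumptions. The usual approach to this problem rests on the approximate controllability of waves. Corollary 1.4 shows that this tool is not available on the whole class.

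#### 1.3.2 Previous counterexamples for rough coefficients

Pliś [P] and Miller [M] showed that weak unique continuation fails for elliptic operators with Hölder coefficients, and Filonov [F] obtained compactly supported eigenfunctions. Their coefficients oscillate on whole slabs, and these examples come with no curvature bound. Here the large oscillations are confined to a sparse family of thin tubes.

Several tools below are borrowed.

- The local approximate solutions come from Hörmander's nonsolvability construction [H, Chapter VI].
- Absorbing a small error into the coefficients is the classical device of [P] and [A].
- The oscillating metric is a corrugation in the spirit of Nash [N].
- The idea that a time change removes negative curvature which is small in the Kato sense is due to Carron, Mondello and Tewodrose [CMT]. It relies on the transformation rule of Sturm [S].

### 1.4 Sketch of the proofs and plan of the paper

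In [LL], smallness is carried by a family of cap-shaped hypersurfaces whose tip travels along a well-chosen geodesic. Thus only the geometry of a thin tube around one curve enters the argument. The cost is exponential in the frequency of the solution *in coordinates*, which is afterwards compared with the eigenvalue and can be much larger than $\sqrt\lambda$.

Thin tubes and large frequencies also appear in our construction. It rests on a local statement, which produces solutions with a prescribed envelope $e^\Psi$. If the level sets of $\Psi$ have everywhere one principal curvature at least $\kappa\gg1$, then the frequency $|\nabla\Psi|$ may grow at relative rate $c\kappa$ in the direction of decay, while $\lambda$ stays fixed.

Periodic graphs in a flat metric cannot have this property, since it fails at their highest points. We use hypersurfaces with a lattice of sharp tips, so that it fails only in thin tubes around the curves followed by the tips. We then change the metric in these tubes (Step 1).

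The tubes have codimension three, so the Newtonian potential of their curvature is small. A small time change therefore restores the Ricci bound (Step 2).

Stacking layers with $\kappa\to\infty$ makes $\Psi$ tend to $-\infty$ at a hypersurface (Step 3). We finally construct local approximate solutions under $e^\Psi$ (Step 4), add them up and remove the error (Step 5).

Section 2 recalls three facts on weighted manifolds. Theorem 1.2 is proved in Section 3, its corollaries in Section 4, and Proposition 1.6 in Appendix A.

### 1.5 Some remarks and further comments

**Remark 1.7 (Other dimensions).** Products of $X$ with closed manifolds give compact RCD spaces of every dimension $n\ge4$ with a nonzero eigenfunction vanishing on a nonempty open set.

**Remark 1.8 (What is not settled).** The weight $V$ is essential, so the manifolds in Theorem 1.2 collapse. We obtain no result for noncollapsed RCD spaces, for Alexandrov spaces, or in dimension three.

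## 2 Three facts on weighted manifolds

**Limits.** A closed weighted manifold with $\mathrm{Ric}_N\ge Kg$ is $\mathrm{RCD}(K,N)$, and this condition is stable under measured Gromov–Hausdorff convergence [EKS, GMS]. In particular, it passes to uniform limits $(\bar g,V)$ on a fixed manifold, where $\bar g$ is a continuous Riemannian metric. For such a metric, the slope of a Lipschitz function $v$ equals $|dv|_{\bar g}$ almost everywhere. Hence $\mathcal L$ is the operator of the closed form $\int|dv|^2_{\bar g}\,d\mathfrak m$ on $H^1(M)$.

**Warped products** (Lott [Lo]). Let $M$ be closed of dimension $4$, and give $M\times S^2$ the metric $g+\sigma^2e^{-V}g_{S^2}$. Its Ricci tensor equals $\mathrm{Ric}_6$ on horizontal vectors, has no mixed terms, and tends to $+\infty$ on vertical unit vectors as $\sigma\to0$. Its volume projects to a multiple of $\mathfrak m$, and its nonnegative Laplacian acts as $\mathcal L$ on functions on $M$.

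**Time changes** (see [S]). Let $n=4$, $\hat g=e^{2\phi}g$ and $\mathfrak m=e^{2\phi}\mathrm{vol}_g=e^{-2\phi}\mathrm{vol}_{\hat g}$. The conformal change formulas give
$$\mathrm{Ric}_N(\hat g,\mathfrak m)=\mathrm{Ric}_g-(\Delta_g\phi)\,g-c_N\,d\phi\otimes d\phi,\qquad c_N=2+\frac4{N-4}.\tag{2.1}$$

## 3 The construction, proof of Theorem 1.2

We may assume $N\le6$. Set
$$t=1+T^{-1}\log|2z_1z_2|\in[-\infty,1],$$
where $T>0$ is so small that $\omega_\eta\subset\{t<0\}$. In this section $t$ is a space variable.

Let $x_l=\arg z_l/2\pi$ for $l=1,2$. The quotient of $S^4$ by these two rotations is a quarter of a two-sphere. The only critical point of $t$ in its interior is the nondegenerate maximum $t=1$, and the other level sets are circles. Parametrize one of them by $x_3\in\mathbb R/\mathbb Z$, and extend $x_3$ as a constant along the gradient lines of $t$. This gives coordinates $(t,x)\in[-\frac12,\frac12]\times\mathbb T^3$ in which the round metric is diagonal:
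$$g_0=G_0\,dt^2+\sum_{l=1}^3G_l\,dx_l^2 .$$
We write $\partial$ for derivatives in these coordinates.

For an integer $\nu\ge1$, set $\tau=\nu T$ and $\lambda=2\nu(2\nu+3)\le10T^{-2}\tau^2$. The spherical harmonic
$$u_0=e^\tau\,\mathrm{Re}\,(2z_1z_2)^\nu=e^{\tau t}\cos\big(2\pi\nu(x_1+x_2)\big)$$
satisfies
$$(\Delta_{g_0}+\lambda)u_0=0,\qquad |(u_0,\partial u_0)|\ge e^{\tau t}.\tag{3.1}$$
We shall modify the geometry in the collar $\Omega=\{0<t<6d\}$, where $d=2^{-j_0}$ is small. The parameter $\tau$ is chosen last.

### 3.1 Step 1: Geometric setting and curved hypersurfaces

Until $d$ is fixed in Step 3, the constants $c,C$ and those implied by $O(\cdot)$ are independent of $d$ and of the index $j$ below.

Fix the following smooth functions.

- $\zeta,\tilde\zeta$ take values in $[0,1]$ and have compact support in $(\frac12,1)$, with $\zeta\not\equiv0$ and $\tilde\zeta=1$ near $\operatorname{supp}\zeta$.
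- $\beta\ge0$ is even, nonincreasing on $[0,\infty)$ and supported in $[-1,1]$, with $\int\beta=1$.
- $b\ge0$ is even, nonincreasing on $[0,\infty)$ and supported in $[-2,2]$, with $b=1$ on $[-1,1]$.

For $j\ge j_0$, the $j$-th *layer* is $\{r/2<t<r\}$, with parameters
$$r=2^{-j},\qquad\kappa=r^{-2},\qquad s=r^{24},\qquad\delta=\kappa s=r^{22},\qquad\ell=r^{60}.$$
Here $s$ is the spacing of the tubes, $\ell$ their width, and $\delta$ the size of the perturbation. We shall use that
$$\kappa\delta=r^{20},\qquad\delta^3/\ell=r^6,\qquad\delta s^{-2}(\ell/s)^{3/4}=r.\tag{3.2}$$
Write $\zeta_j=\zeta(t/r)$ and $\tilde\zeta_j=\tilde\zeta(t/r)$, and set $\mathcal K(t)=\sum_{j\ge j_0}4^j\zeta(2^jt)$.

Let $h$ be the even $s$-periodic function with $h(0)=0$ and
$$h''(x)=\kappa-\frac\delta\ell\,\beta(x/\ell)\quad\text{for }|x|\le s/2 .$$
It is smooth, since the right-hand side has mean zero. On $[0,s/2]$ the function $h'$ is convex and vanishes at both ends, so $h'\le0$ there. Also $|h'|\le\delta$ and $|h|\le\delta s$.

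Our hypersurfaces are the level sets of the function given in the layer by
$$f=t+\zeta_j\sum_{l=1}^3h(x_l).$$
By (3.2), $\partial_tf=1+O(r)$, $\partial_lf=O(\delta)$, and $\partial_t^2f$, $\partial_t\partial_lf$ are $O(1)$. In particular, $f$ maps the layer onto $(r/2,r)$.

Divide $\mathbb T^3$ into cubes of side $s$ centered at the points $x^0$ of the lattice $(s\mathbb Z/\mathbb Z)^3$. On each cube, set $y=(x-x^0)/\ell$ and
$$g=g_0+\sum_{l=1}^3a_l\,dx_l^2,\qquad a_l=A\,\delta\,\zeta_j\,b(y_l)\,\sin\Big(\frac t\ell+\frac{2\pi l}3\Big)\prod_{m=1}^3b(y_m/2),$$
where $A$ is a constant. Thus $g=g_0$ outside the *tubes* $\{t\in\operatorname{supp}\zeta_j,\ \max_l|y_l|\le4\}$. Outside the layers we set $f=t$ and $g=g_0$. Gradients, Hessians and inner products now refer to $g$.

**Lemma 3.1.** *One can fix $A$ so that, for all small $d$, one has on $\Omega$*
$$c\le|\nabla f|\le C,\qquad|\nabla^2f(\nabla f,\nabla f)|\le C,$$
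*and at each point of $\Omega$ there is a unit vector $v\perp\nabla f$ with $\nabla^2f(v,v)\ge c\,\mathcal K(f)-C$.*

*Proof.* Only the layers need attention. Given $A$, we take $d$ so small that $Ar\le1$.

Let $Y=\nabla f$. Since $g$ is diagonal, its components satisfy $c\le Y^0\le C$ and $Y^l=O(\delta)$, with constants independent of $A$. For any vector $v$,
$$\nabla^2f(v,v)=\partial^2f(v,v)+\tfrac12(\partial_Yg)(v,v)-(\partial_vg)(v,Y).\tag{3.3}$$
If $v=Y$, every term containing $h''$ or $\partial a_l$ also contains two factors $Y^l$. The result is therefore $O(1+A\delta^3/\ell)=O(1)$.

Next take $v_l=\partial_l-(\partial_lf/\partial_tf)\partial_t$. This vector is orthogonal to $\nabla f$, and its length lies between $c$ and $C$. Formula (3.3) gives
$$\nabla^2f(v_l,v_l)=\zeta_jh''(x_l)+\tfrac12Ya_l-Y^l\,v_la_l+O(1).\tag{3.4}$$
If $|y_l|\ge2$ for some $l$, then $da_l=0$ and $h''(x_l)=\kappa$. For this $l$, (3.4) is at least $\kappa\zeta_j-C$.

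Otherwise, the product in the definition of $a_l$ equals $1$ near the point. Choose $l$ with $\cos(t/\ell+2\pi l/3)\ge\frac12$. Then
$$
\begin{aligned}
\tfrac12Ya_l-Y^lv_la_l&=\big(\tfrac12Y^0+O(\delta^2)\big)\partial_ta_l+O(\delta)\,\partial_la_l\\
&\ge\frac{A\delta\zeta_j}\ell\big(2c_1b(y_l)-C\delta|b'(y_l)|\big)-C,
\end{aligned}
$$
where $c_1>0$ is independent of $A$. As $b$ is nonnegative, we have $b'^2\le Cb$, and so $C\delta|b'|\le c_1b+C'\delta^2$. By (3.2), the expression above is at least $Ac_1\delta\ell^{-1}\zeta_j\,b(y_l)-C$.

Fix $A\ge1$ with $Ac_1\ge\max\beta$. The last term then compensates the negative part of $\zeta_jh''$, and (3.4) is again at least $\kappa\zeta_j-C$. Finally, $\kappa\zeta_j=\mathcal K(t)=\mathcal K(f)+O(r^{-3}\delta s)$. ∎

### 3.2 Step 2: Restoring the curvature bound

**Lemma 3.2.** *For all small $d$, there is a smooth function $\phi$ on $\Omega$, vanishing outside the layers and near their boundaries, such that $|\phi|\le C\delta$ in each layer and*
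$$\mathrm{Ric}_g-(\Delta_g\phi)g-c_N\,d\phi\otimes d\phi\ge(3-Cd)\,g,\qquad\langle\nabla\phi,\nabla f\rangle\ge-C .$$

*Proof.* On each cube of the $j$-th layer, set
$$R^2=1+\sum_lG_l(t,x^0)\,y_l^2,\qquad P=R^{-3/4},\qquad Z=\ell^{-2}R^{-11/4},$$
$$\vartheta=\tilde\zeta_j\prod_lb\big(8(x_l-x_l^0)/s\big),\qquad\phi=B\delta\,\vartheta P,$$
where the constant $B$ is chosen below.

We first estimate $\Delta_gP$. A computation in three variables gives
$$\sum_lG_l(t,x^0)^{-1}\partial_l^2P=\Big(-\frac94+\frac{33}{16}\,\frac{R^2-1}{R^2}\Big)Z\le-\frac3{16}Z .$$
Since $\ell R\le Cs$ on the cube, we also have
$$|\partial_x^2P|\le CZ,\qquad|\partial_xP|\le C\ell RZ,\qquad P+|\partial_tP|+|\partial_t^2P|\le Cs^2Z .$$
The coefficient of $\partial_l^2$ in $\Delta_g$ is $G_l(t,x^0)^{-1}+O(\delta)$. The first order coefficients are $O(1)$ outside the tube. Inside the tube they are $O(\delta/\ell)$, and there $R\le C$. Hence $\Delta_gP\le-Z/8$ for small $d$. Moreover $|dP|^2\le CZ$.

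Next we include the cutoff. The function $\vartheta$ equals $1$ near the tube. Its first two derivatives in $t$ are $O(\kappa)$. Its derivatives of order $m\ge1$ in $x$ are $O(s^{-m})$ and are supported where $R\ge cs/\ell$. By (3.2),
$$-\Delta_g\phi\ge\tfrac18B\delta\vartheta Z-CBr,\qquad|d\phi|^2\le CB^2\delta^2\vartheta Z+CB^2r .$$

Outside the tubes, $\mathrm{Ric}_g=3g$. Inside them, $|\mathrm{Ric}_g-3g|\le C\delta\ell^{-2}\le C\delta\vartheta Z$. The first inequality of the lemma follows by fixing $B$ large and then taking $d$ small.

For the second one, observe that both $\partial_l\phi$ and $\partial_lf$ have the sign opposite to that of $x_l-x_l^0$. Since $g$ is diagonal, $\langle\nabla\phi,\nabla f\rangle\ge G_0^{-1}\partial_t\phi\,\partial_tf\ge-C$. ∎

We extend $\phi$ by zero to $S^4$.

### 3.3 Step 3: Choice of the envelope

At a point of $\Omega$, let $v$ be given by Lemma 3.1. For a number $q_0\in[0,400T^{-2}]$, set
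$$e_1=\nabla f,\qquad e_2=(|e_1|^2+q_0)^{1/2}\,v.\tag{3.5}$$
Lemmas 3.1 and 3.2 provide $c_2,C_2>0$, independent of $d$ and $q_0$, such that
$$\nabla^2f(e_1,e_1)+\nabla^2f(e_2,e_2)+q_0\langle\nabla\phi,e_1\rangle\ge|e_1|^4\big(c_2\mathcal K(f)-C_2\big).\tag{3.6}$$
Define $F$ on $(0,6d]$ by
$$F''/F'=C_2+1-c_2\mathcal K,\qquad F'(6d)=\tfrac12,\qquad F(3d)=3d.\tag{3.7}$$

We now fix $d$ so small that $F'\ge\frac12e^{-6d(C_2+1)}\ge\frac14$, and that the pair $(e^{2\phi}g,e^{2\phi}\mathrm{vol}_g)$ satisfies
$$|e^{2\phi}g-g_0|_{g_0}+2|\phi|\le\eta/4,\qquad\mathrm{Ric}_N\ge(3-\eta/4)\,e^{2\phi}g\quad\text{on }\Omega.\tag{3.8}$$
This is possible by (2.1) and Lemma 3.2. From now on, constants may depend on $d$ but not on $\tau$. Set
$$\Psi=\tau F(f),\qquad\Lambda=\tau F'(f),\qquad q=\lambda e^{2\phi}.$$
The function $\Lambda$ is the local frequency, and $q/\Lambda^2\le400T^{-2}$.

Since $F'\le\frac12$ on $[d,6d]$, we have
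$$\Psi\ge\tau t+\tau d/2\ \text{ for }d\le t\le2d,\qquad\Psi\le\tau t-\tau d/2\ \text{ for }4d\le t<6d.\tag{3.9}$$
The $j$-th layer contributes $2^j\int\zeta$ to the integral of $\mathcal K$, and $\mathcal K\le Ct^{-2}$. Hence
$$\Lambda\ge c\tau e^{c/t},\qquad|\partial\log\Lambda|\le Ct^{-2},\qquad\Psi\le C\tau-ct^2\Lambda.\tag{3.10}$$
The last inequality follows, for small $t$, by integrating $F'$ over $[f,f+f^2]$.

Call a quantity *moderate* if it is bounded by $Ct^{-C}$ for some $C$ independent of $\tau$. Every derivative of $g$, $g^{-1}$, $f$, $\phi$, and every derivative of positive order of $\log\Lambda$, is moderate. We shall repeatedly use two consequences of (3.10), which hold uniformly on $\Omega$.

- Given $\sigma>0$, a moderate quantity is at most $\Lambda^\sigma$ when $\tau$ is large.
- Over distances at most $\Lambda^{-1/3}$, the functions $t$ and $\Lambda$ change by factors $1+o(1)$ as $\tau\to\infty$.

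### 3.4 Step 4: Local solutions under the envelope

For a real function $w$, write $\mathcal Jw=e^{-\Psi}(w,\partial w)\in\mathbb R^5$. Balls are taken in the coordinates $(t,x)$.

**Lemma 3.3.** *Let $M$ be a positive integer and let $\tau$ be large. For every point $p$ with $0<t(p)\le5d$, there are real functions $w_{p,0},\dots,w_{p,4}\in C_c^\infty\big(B(p,\Lambda(p)^{-2/5})\big)$ such that:*

1. *$|\partial^\alpha w_{p,m}|\le C_\alpha\Lambda^{|\alpha|+1}e^\Psi$ for all $\alpha$, with $C_\alpha$ independent of $p$ and $\tau$;*
2. *$|\partial^\alpha(\Delta_g+q)w_{p,m}|\le\Lambda^{-M}e^\Psi$ for $|\alpha|\le3$;*
3. *$|\det(\mathcal Jw_{p,0},\dots,\mathcal Jw_{p,4})|\ge\frac14$ on $B(p,3\Lambda(p)^{-20})$.*

*Proof.* In this proof $\Lambda=\Lambda(p)$, and $y\in\mathbb R^4$ denotes the coordinates $(t,x)$ recentered at $p$. Set $\psi=(\Psi-\Psi(p))/\Lambda$ and $\tilde q=q/\Lambda^2$. All derivatives of these functions are moderate for $|y|\le\Lambda^{-1/3}$.

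Take $q_0=\tilde q(p)$ in (3.5), and let $\xi=e_1+ie_2$. With $g$ extended bilinearly, $g(\xi,\xi)+q_0=0$. By (3.6) and (3.7), at $p$ we have
$$\mu:=\frac{\nabla^2\psi(e_1,e_1)+\nabla^2\psi(e_2,e_2)+\frac12d\tilde q(e_1)}{|e_1|^2+|e_2|^2}\ge c .$$

*The phase.* Let $Q_1=\nabla^2\psi-\mu g$ at $p$. There is a real symmetric form $Q_2$ of moderate size with
$$Q_2(e_1,\cdot)=-Q_1(e_2,\cdot),\qquad Q_2(e_2,\cdot)=Q_1(e_1,\cdot)+\tfrac12d\tilde q .$$
Indeed, the only compatibility condition is $Q_2(e_1,e_2)=Q_2(e_2,e_1)$, and this is the definition of $\mu$. The form $Q=Q_1+iQ_2$ satisfies $2Q(\xi,\cdot)+d\tilde q=0$.

Hence any function $\theta$ with $\theta(p)=0$, $\nabla\theta(p)=\xi$ and $\nabla^2\theta(p)=Q$ satisfies
$$\mathcal E:=g(\nabla\theta,\nabla\theta)+\tilde q=O(|y|^2).$$
The operator $\xi\cdot\partial$ maps homogeneous polynomials of degree $m+1$ onto those of degree $m$, with a uniformly bounded right inverse. Adding to $\theta$ a homogeneous polynomial $\theta_{m+1}$ of degree $m+1\ge3$ changes $\mathcal E$ by $2\xi\cdot\partial\theta_{m+1}+O(|y|^{m+1})$.

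Let $L=3M+20$. By induction we obtain a polynomial $\theta$ with moderate coefficients such that $\mathcal E$ vanishes to order $L$ at $p$. The function $\mathrm{Re}\,\theta-\psi$ has zero value, zero gradient and Hessian $-\mu g$ at $p$. For large $\tau$, it follows that
$$\mathrm{Re}\,\theta\le\psi-c|y|^2\qquad\text{for }|y|\le\Lambda^{-2/5}.\tag{3.11}$$

*The amplitude.* Let $\mathcal T=2g(\nabla\theta,\nabla\cdot)+\Delta_g\theta$. Choose $c_0\in\mathbb C$ and a complex covector $\varpi$, both moderate, with
$$2\varpi(\xi)+c_0\Delta_g\theta(p)=0 .$$
The same induction gives polynomials $W_0,\dots,W_L$ with moderate coefficients such that $\mathcal TW_m+\Delta_gW_{m-1}$ vanishes to order $L$ at $p$. Here $W_{-1}=0$, $(W_0,dW_0)(p)=(c_0,\varpi)$, and $W_m(p)=0$ for $m\ge1$. For $W=\sum_m\Lambda^{-m}W_m$, we have
$$e^{-\Lambda\theta}(\Delta_g+q)(e^{\Lambda\theta}W)=\Lambda^2\mathcal EW+\sum_{m=0}^L\Lambda^{1-m}(\mathcal TW_m+\Delta_gW_{m-1})+\Lambda^{-L}\Delta_gW_L .$$

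Take $\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$, and set
$$w=\mathrm{Re}\big(\chi(\Lambda^{2/5}y)\,W\,e^{\Psi(p)+\Lambda\theta}\big).$$
Item 1 follows from (3.11). For $|\alpha|\le3$, the quantity $e^{-\Psi}|\partial^\alpha(\Delta_g+q)w|$ is at most a moderate multiple of
$$\Lambda^5\big(\Lambda^{-2(L-3)/5}+e^{-c\Lambda^{1/5}}\big).$$
This gives Item 2.

*The jets.* For $w_{p,0}$ we take $c_0=1$. For $w_{p,m}$ with $1\le m\le4$, we take $c_0=0$ and $\varpi=dy_m+i\varpi'$, where the real covector $\varpi'$ satisfies $\varpi'(e_1)=-dy_m(e_2)$ and $\varpi'(e_2)=dy_m(e_1)$. Then $\mathcal Jw_{p,0}(p)$ has first component $1$, and $\mathcal Jw_{p,m}(p)=(0,dy_m+O(\Lambda^{-1/2}))$.

The determinant is thus $1+o(1)$ at $p$. By Item 1 its gradient is $O(\Lambda^{11})$, which gives Item 3. ∎

### 3.5 Step 5: From local solutions to an exact eigenfunction

Choose a maximal family of points $p\in\{0<t\le5d\}$ such that the balls $B(p,\Lambda(p)^{-20})$ are disjoint. Since $\Lambda$ varies slowly, the balls $B(p,3\Lambda(p)^{-20})$ cover this region. By a volume count, each point lies in at most $\Lambda^{80}$ of the balls $B(p,\Lambda(p)^{-2/5})$.

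Let $\chi_0(t)\in[0,1]$ be smooth, equal to $0$ for $t\le d$ and to $1$ for $t\ge2d$. Given coefficients $\varepsilon_{p,m}\in[-1,1]$, set
$$u=\chi_0u_0+\sum_{p,m}\varepsilon_{p,m}w_{p,m},\qquad E=(\Delta_g+q)u,\qquad\Theta=e^\Psi+\chi_0e^{\tau t}.$$
For $t\ge d$ we have $g=g_0$ and $q=\lambda$. The error produced by $\chi_0u_0$ is therefore supported in $\{d\le t\le2d\}$, and it is exponentially small relative to $e^\Psi$ by (3.9). For large $\tau$, Lemma 3.3 gives on $\Omega$
$$|\partial^\alpha u|\le\Lambda^{90}\Theta\quad(|\alpha|\le4),\qquad|\partial^\alpha E|\le\Lambda^{81-M}\Theta\quad(|\alpha|\le3).\tag{3.12}$$
Also $E=0$ for $t\ge11d/2$.

By Item 1 of Lemma 3.3 and (3.10), all derivatives of $u$ tend to zero as $t\to0^+$. Thus $u$, which is zero on $\{t\le0\}$, belongs to $C^\infty(S^4)$. It equals $u_0$ for $t\ge6d$.

**Lemma 3.4.** *For large $\tau$, the coefficients can be chosen so that $|(u,\partial u)|\ge\Lambda^{-1700}\Theta$ on $\Omega$.*

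*Proof.* Take the $\varepsilon_{p,m}$ independent and uniformly distributed in $[-1,1]$. Fix a point of $\{0<t\le5d\}$. It lies in some ball $B(p,3\Lambda(p)^{-20})$. Condition on all coefficients except the five attached to $p$. By Item 3 of Lemma 3.3, the value of $\mathcal Ju$ at this point has a density bounded by $1$ in $\mathbb R^5$.

Since $9/2<5$, the expectation of $|\mathcal Ju|^{-9/2}$ is bounded by an absolute constant. We may therefore fix coefficients for which
$$\int_{\{0<t\le5d\}}|\mathcal Ju|^{-9/2}\,dt\,dx\le C.\tag{3.13}$$

Consider first a point where $\Theta\ge\Lambda^{95}e^\Psi$. By (3.9) we have $t>2d$, so $\chi_0=1$ nearby. The sum of the local solutions and its gradient are at most $\Lambda^{90}e^\Psi$. Then (3.1) gives $|(u,\partial u)|\ge\Theta/2$.

At any other point, (3.9) gives $t<4d$. The gradient of $\log(\Theta e^{-\Psi})$ is $O(\Lambda)$, so $\Theta\le C\Lambda^{95}e^\Psi$ on the ball of radius $\Lambda^{-1}$ about the point. By (3.12), $\mathcal Ju$ is $\Lambda^{200}$-Lipschitz on that ball.

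Suppose that $|\mathcal Ju|\le\sigma\le1$ at the center. Then $|\mathcal Ju|\le2\sigma$ on a ball of radius $\sigma\Lambda^{-200}$, and (3.13) yields $\sigma^{-1/2}\Lambda^{-800}\le C$. Hence $|\mathcal Ju|\ge c\Lambda^{-1600}$ at the center. Since $e^\Psi\ge\Lambda^{-95}\Theta$ there, the lemma follows. ∎

We now remove the error. On $\Omega$, define
$$\mathsf e=\frac E{u^2+|\nabla u|^2},\qquad\gamma=1-\mathsf eu,\qquad\rho=1+q^{-1}\big(\operatorname{div}_g(\mathsf e\nabla u)-\mathsf eu\big),$$
and set $\gamma=\rho=1$ elsewhere. We have
$$\operatorname{div}_g(\mathsf eu\nabla u)=\mathsf e|\nabla u|^2+u\operatorname{div}_g(\mathsf e\nabla u)=E+q(\rho-1)u,$$
and hence
$$\operatorname{div}_g(\gamma\nabla u)+\lambda\rho e^{2\phi}u=0\qquad\text{on }\{t\ne0\}.\tag{3.14}$$

The derivatives of order at most two of $\gamma-1$ and $\rho-1$ are sums of terms of the following kind. Each term is linear in a derivative of $E$ of order at most three, involves derivatives of $u$ of order at most four, and is homogeneous of degree zero in $(E,u)$. So the factors $\Theta$ cancel, and (3.12) and Lemma 3.4 bound each term by $\Lambda^{M_0-M}$, with $M_0$ independent of $M$.

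We fix $M=M_0+2$. For large $\tau$, we obtain
$$|\partial^\alpha(\gamma-1)|+|\partial^\alpha(\rho-1)|\le\Lambda^{-1}\qquad\text{on }\Omega,\quad|\alpha|\le2.\tag{3.15}$$

### 3.6 End of the proof of Theorem 1.2

Set
$$\bar g=\frac\rho\gamma\,e^{2\phi}g,\qquad\mathfrak m=\rho\,e^{2\phi}\mathrm{vol}_g,\qquad\text{so that}\quad V=2\phi+\log\rho-2\log\gamma.\tag{3.16}$$
These objects are smooth outside $\{t=0\}$. They are continuous on $S^4$, because $g-g_0$, $\phi$, $\gamma-1$ and $\rho-1$ tend to zero as $t\to0^+$. Item 1 follows from (3.8) and (3.15).

The Dirichlet form of $X$ is $\int\gamma|dv|_g^2\,d\mathrm{vol}_g$. Test (3.14) against $\chi_0(2^md\,t)\,v$, where $v$ is smooth, and let $m\to\infty$. The term containing the derivative of the cutoff tends to zero, since $\partial u\to0$ as $t\to0$. Hence $\mathcal Lu=\lambda u$ on $X$, which is Item 3.

For Item 2, we define smooth pairs $(\bar g_m,V_m)$, $m>j_0$, by (3.16) after two changes:

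- replace $(g,\phi)$ by $(g_0,0)$ on $\{t\le2^{-m}\}$;
- multiply $\gamma-1$ and $\rho-1$ by $\chi_0(2^md\,t)$.

The first change deletes whole layers, so it preserves (3.8). The derivatives of the cutoff in the second change are moderate, uniformly in $m$.

The tensor $\mathrm{Ric}_N$ is polynomial in the inverse metric and in the first two derivatives of the metric and of $V$. All of these are moderate. By (3.15), the factors $\gamma$ and $\rho$ therefore change $\mathrm{Ric}_N$ by a moderate multiple of $\Lambda^{-1}$, which is $O(\tau^{-1/2})$ uniformly in $m$. We finally fix $\tau$ so large that
$$\mathrm{Ric}_N(\bar g_m,V_m)\ge(3-\eta/2)\,\bar g_m\qquad\text{for all }m.\tag{3.17}$$

The pairs $(\bar g_m,V_m)$ converge uniformly to $(\bar g,V)$, so $X$ is $\mathrm{RCD}(3-\eta,N)$. Since $\mathrm{Ric}_6\ge\mathrm{Ric}_N$, the metrics
$$G_m=\bar g_m+\sigma_m^2e^{-V_m}g_{S^2}$$
have $\mathrm{Ric}\ge3-\eta$ if $\sigma_m\to0$ fast enough. They converge to $X$, and the proof is complete. ∎

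## 4 Proofs of the corollaries

*Proof of Corollary 1.3.* The space $X\times\mathbb R$ is the pointed limit of the weighted manifolds $(S^4,\bar g_m,V_m)\times\mathbb R$, which have $\mathrm{Ric}_{N+1}\ge0$. It is also the pointed limit of the manifolds $(S^4\times S^2,G_m)\times\mathbb R$. The function $(x,y)\mapsto e^{\sqrt\lambda y}u(x)$ is harmonic and nonzero, and it vanishes on $\omega_\eta\times\mathbb R$. ∎

*Proof of Corollary 1.4.* Since $u=0$ on $\omega_\eta$, the component $(v,u)_{L^2(\mathfrak m)}$ of a solution satisfies an ordinary differential equation which does not involve the control. Starting from zero data, every reachable state is therefore orthogonal to $u$. ∎

*Proof of Corollary 1.5.* We first arrange that *all* eigenfunctions with eigenvalue $\lambda$ vanish on $\{t<0\}$. Let $\mathcal H_0\ni u$ be the space of those which do. Take a smooth function $\vartheta\ge0$ which is positive exactly on $\{t<0\}$, and replace $\rho$ by $\rho+\sigma\vartheta$ in (3.16) and in the approximations.

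This leaves the Dirichlet form unchanged and adds $\sigma\vartheta\,\mathrm{vol}_{g_0}$ to $\mathfrak m$. The elements of $\mathcal H_0$ remain eigenfunctions with eigenvalue $\lambda$, and (3.17) is altered by $O(\sigma)$.

Suppose that, along a sequence $\sigma\to0^+$, there are new eigenfunctions $v_\sigma$ with eigenvalue $\lambda$, normalized and orthogonal to $\mathcal H_0$ in $L^2(\mathfrak m)$. By Rellich's theorem, a subsequence converges in $L^2$ to a normalized eigenfunction $v\perp\mathcal H_0$ of the original space, with the same eigenvalue. Testing each equation against the other solution gives $\int\vartheta v_\sigma v\,d\mathrm{vol}_{g_0}=0$. In the limit we get $v\in\mathcal H_0$, a contradiction. So we can fix a small $\sigma>0$ for which the eigenspace is exactly $\mathcal H_0$.

By uniform convergence and the min-max principle, $(\bar g_m,V_m)$ has an eigenvalue $\lambda_m\to\lambda$. The corresponding normalized eigenfunctions $\varphi_m$ are bounded in $H^1$, so a subsequence converges in $L^2$ to an element of $\mathcal H_0$. By Section 2, they lift to eigenfunctions of $G_m$. This proves the first assertion, since the unit ball centered at a point $o$ above the pole $z_3=1$ lies in $\omega_\eta\times S^2$.

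For large $m$, the diameter of $M_m$ is at most $4$. The second assertion follows by taking the harmonic functions $e^{\sqrt{\lambda_m}y}\varphi_m$ and the balls centered at $(o,0)$. Indeed, the ball of radius $5$ contains $M_m\times(-3,3)$, and the volumes of the three balls are comparable to $\mathrm{vol}(M_m)$ by the Bishop–Gromov inequality. ∎

## A On the role of the assumptions: Proof of Proposition 1.6

We may assume $r_0\le1$. Constants depend only on $n,v_0,D,r_0$. Let $\varrho(x)\in(0,1]$ be the $C^1$ harmonic radius. It satisfies $\varrho(y)\ge\varrho(x)/2$ when $\mathrm{dist}(x,y)\le\varrho(x)/4$. For $R$ in a bounded range and $0<\sigma\le1$, volume comparison and the estimates of Cheeger and Naber [CN] give
$$\mathrm{vol}\,B(x,R)\ge cR^n,\qquad\mathrm{vol}\big(B(x,R)\cap\{\varrho\le\sigma R\}\big)\le C\sigma^2R^n.\tag{A.1}$$

Normalize $\varphi$ by $\max|\varphi|=|\varphi(x_*)|=1$, and let $R_j=2^{-j}r_0/4$. By (A.1), there are points $x_0\in B(p,R_0)$ and $x_j\in B(x_*,R_j)$ for $j\ge1$, such that $\varrho(x_j)\ge c_0R_j$. They satisfy $\mathrm{dist}(x_j,x_{j+1})\le CR_j$.

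*Choice of geodesics.* The segment inequality [CC, Theorem 2.11] bounds the mean of the integrals of a nonnegative function along minimizing geodesics between $B(x_j,c_0R_j/8)$ and $B(x_{j+1},c_0R_j/8)$ by $CR_j^{1-n}$ times its integral over $B(x_j,CR_j)$. By (A.1), one such geodesic spends length at most $C\sigma^2R_j$ in $\{\varrho\le2\sigma R_j\}$.

If this geodesic met $\{\varrho<\sigma R_j\}$, with $\sigma$ small, that length would be at least $\sigma R_j/2$. So, for a small fixed $\sigma$, the points $x_j$ and $x_{j+1}$ are joined by a path of length at most $CR_j$ on which $\varrho\ge\sigma R_j$.

*Propagation of smallness.* The function $U=e^{\sqrt\lambda(y-1)}\varphi$ is harmonic and bounded by $1$ on $M\times[-1,1]$. Along the path, on concentric balls with $a=\sigma R_j/100$, it satisfies the three-ball inequality for Lipschitz coefficients [ARRV]:
$$\sup_{B_{2a}}|U|\le C\big(\sup_{B_a}|U|\big)^{\theta_0},\qquad0<\theta_0<1 .$$
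Let $m_j$ be the supremum of $|U|$ on the ball of radius $\sigma R_j/100$ centered at $(x_j,0)$. A bounded number of applications gives $m_{j+1}\le Cm_j^\theta$ with a fixed $\theta\in(0,1)$. Hence $m_j\le C'm_0^{\theta^j}$.

*Comparison with the eigenvalue.* The Cheng–Yau gradient estimate [CY], applied to $U$, gives $|\nabla\varphi|\le C(1+\lambda)^{1/2}$. Thus $m_j\ge\frac12e^{-\sqrt\lambda}$ for some $j$ with $2^j\le C(1+\lambda)^{1/2}$. Consequently,
$$\sup_{B(p,r_0/2)}|\varphi|\ge m_0\ge\exp\big(-C(1+\lambda)^{k/2}\big),\qquad k=1+\log_2(1/\theta).$$
The gradient bound and (A.1) turn this into a lower bound of the same form for $\|\varphi\|_{L^2(B(p,r_0))}$. Since $\|\varphi\|_{L^2(M)}\le C$, the proposition follows. ∎
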